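\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title{Random groups are incoherent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study subgroups of random groups in Gromov's density model. We prove that at every density $0<d<\frac12$, a random group asymptotically almost surely has a finitely generated subgroup which is not finitely presented. This includes the densities at which the group has property (T).

The result comes from an embedding theorem. For any integers $k>\frac1d$ and $q\geq 2$, the random group has a quasiconvex subgroup isomorphic to a finite index subgroup of Bourdon's group, associated with the building of thickness $q$ made of right-angled $2k$-gons. To obtain it we cut a compact quotient of the building into pieces, and subdivide them so that every subcomplex of a piece is sparse enough to be filled by random relators.

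Incoherence then follows by a Morse theoretic argument of Wise.
\end{abstract}

\maketitle

\section{Introduction}\label{int}

Random presentations give a precise meaning to the notion of a typical finitely presented group. As with random graphs and random complexes, one lets the size of the object grow and asks which properties hold asymptotically almost surely (a.a.s.). A great deal is known in this sense about the geometry of a random group, and much less about its subgroups.

The standard setting is the density model of Gromov \cite{gr}, which has $m$ generators and $(2m-1)^{d\ell}$ random relators of length $\ell$. For $d>\frac12$ the group has at most two elements. For $d<\frac12$ it is infinite and hyperbolic, and its presentation complex is aspherical \cite{gr,o1}. For $d<\frac16$ it is cubulated \cite{ow}, whereas for $d>\frac13$ it has property (T) \cite{z,kk}. Calegari and Walker \cite{cw} found surface subgroups at every density below $\frac12$, and Calegari and Wilton \cite{cwi} found 3-manifold subgroups.

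A group is \emph{coherent} if its finitely generated subgroups are finitely presented. Surface groups and 3-manifold groups are coherent. On the other hand, Wise's conjectures \cite{w2} predict that a nontrivial group is incoherent if it is the fundamental group of a compact aspherical 2-complex of positive Euler characteristic. Random groups of positive density are the basic test case. Coherence in the few-relator model was studied by Kielak, Kropholler and Wilkes \cite{kkw}. Recently Fisher, Linton and S\'anchez-Peralta \cite{fls} proved incoherence of two-dimensional virtually RFRS groups with nonzero second $\ell^2$-Betti number. Together with \cite{ow} and Agol's theorem \cite{a}, this covers the densities $d<\frac16$. We know of no earlier result for the remaining densities. That method needs finite index subgroups which map onto $\Z$, so it cannot reach groups with property (T).

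Here we settle the question for all densities: \emph{for every $0<d<\frac12$ a random group is a.a.s.\ incoherent.} We do so by showing that it contains finite index subgroups of Bourdon's groups \cite{bo}, of any prescribed thickness. Thickness 2 gives closed surfaces, and large thickness gives incoherent groups.

The starting point is an idea of Farber and Nowik \cite{fn}. To place an arbitrary 2-complex in a random simplicial complex, they subdivide it until \emph{every} subcomplex has density on the correct side of the threshold, after which a moment computation applies. We use no theorem of \cite{fn}, but we follow this principle, with the density measured relative to the graphs along which our pieces will be glued. Several other ideas are borrowed. Gluing pieces along cuffs comes from Kahn and Markovic \cite{km}, and building $\pi_1$-injective complexes out of relators comes from \cite{cw}. Mackay \cite{ma} embedded infinite branching complexes, not invariant under a subgroup, in Cayley complexes of random groups. Our treatment of repeated relators in a diagram is Ollivier's \cite{o1}. The incoherence of thick Bourdon groups is due to Wise \cite{w1}, and we include a version of his proof for completeness.

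\section{Background}\label{bg}

Fix $m\geq2$ and $0<d<\frac12$, and put $b=2m-1$. Let $W$ be the set of cyclically reduced words of length $\ell$ in $a_1^{\pm1},\dots,a_m^{\pm1}$, so that $b^\ell\leq |W|\leq 2mb^{\ell-1}$. Let $N=\lfloor b^{d\ell}\rfloor$, and let $r_1,\dots,r_N$ be independent uniform elements of $W$. The random group is
$$G=\langle a_1,\dots,a_m \mid r_1,\dots,r_N\rangle .$$
All limits are taken as $\ell\to\infty$. The constants implicit in $O(\cdot)$ and $\asymp$ may depend on any parameter other than $\ell$. We put $\theta=N/|W|\asymp b^{(d-1)\ell}$.

In a uniformly random reduced word, each letter takes any given value with probability at most $\frac1b$, conditionally on the earlier letters. This has the following consequence.

\begin{itemize}
\item[$(*)$] Take a bounded number of independent words, each uniform in a set which contains a fraction bounded below of all reduced words of its length. The probability that each of $j$ given positions carries a letter prescribed by earlier positions is $O(b^{-j})$.
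\end{itemize}

A van Kampen diagram $D$ is planar and contractible, but need not be a disc. Its number of faces is denoted $|D|$. Each face carries the index $j$ of a relator, and each side of a face occupies a definite position in $r_j$. We call $D$ \emph{reduced} if the two sides of an edge never occupy the same position in the same relator. Diagrams of minimal area are reduced. We write $|x-y|$ for distance, and $(x|y)_w=\frac12(|x-w|+|y-w|-|x-y|)$.

The next theorem is due to Gromov and Ollivier. In this quantitative form it follows from Theorem 2 and Corollary 3 of \cite{o2}.

\begin{thm}\label{hyp}
There is a constant $C_0=C_0(d)$ such that a.a.s.\ the following hold.
\begin{enumerate}
\item Every word $w$ which is trivial in $G$ is the boundary word of a reduced diagram with at most $\frac{2|w|}{(1-2d)\ell}$ faces.
\item With $\delta=C_0\ell$, any four elements of $G$ satisfy
$$(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta.$$
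\end{enumerate}
\end{thm}

We now describe the complexes we wish to map. Let $k\geq3$ and $q\geq2$, and write $[q]=\{1,\dots,q\}$. For each $x\in[q]^{\Z/2k}$ take an oriented $2k$-gon with sides numbered $1,\dots,2k$ in cyclic order. Identify side $i$ of $x$ with side $i$ of $x'$, preserving orientation, whenever $x$ and $x'$ differ only in coordinate $i$. Call the result $X=X_{k,q}$. The edges arising from sides numbered $i$ have \emph{type} $i$.

Each edge of $X$ lies in $q$ faces, and each vertex link is the complete bipartite graph $K_{q,q}$. With regular right-angled hyperbolic polygons as faces, $X$ is locally CAT$(-1)$ and hence aspherical \cite[Chapter II.5]{bh}. Its universal cover is Bourdon's building, and $\pi_1X$ has index $q^{2k}$ in Bourdon's group
$$\langle s_i,\ i\in\Z/2k \mid s_i^q,\ [s_i,s_{i+1}]\rangle.$$

\section{Statement of result}\label{sr}

\begin{thm}\label{t1}
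Let $m\geq2$ and $0<d<\frac12$, and let $k>\frac1d$ and $q\geq2$ be integers. Then a.a.s.\ $G$ has a quasiconvex subgroup isomorphic to the fundamental group of a connected finite cover of $X_{k,q}$.
\end{thm}

\begin{cor}\label{t2}
Let $m\geq2$ and $0<d<\frac12$. Then a.a.s.\ $G$ is incoherent. More precisely, it has a quasiconvex subgroup $H$ with a surjection $H\to\Z$ whose kernel is finitely generated but not finitely presented.
\end{cor}

Suppose the edges of a connected cover $Z$ of $X$ are labelled by nonempty words, so that every face reads a relator. We give each edge the length of its word, which is at most $\ell$, and use the resulting path metric on the 1-skeleton of the universal cover $\tilde Z$. Reading labels defines a homomorphism $\pi_1Z\to G$, and an equivariant 1-Lipschitz map $\phi$ from the vertices of $\tilde Z$ to $G$. Most of our work goes into the following local statement.

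\begin{prop}\label{m}
Let $m,d,k,q$ be as in Theorem \ref{t1}, and fix $L>0$. Then a.a.s.\ there is a connected finite cover $Z$ of $X$, labelled as above, such that any two distinct vertices $x,y$ of $\tilde Z$ with $|x-y|\leq L\ell$ satisfy
\begin{enumerate}
\item $\phi(x)\neq\phi(y)$.
\item $|\phi(x)-\phi(y)|\geq|x-y|-\ell$.
\end{enumerate}
\end{prop}

Theorem \ref{t1} follows by the usual local-to-global argument. Take $R=2C_0+4$ and $L=4R+2$, and let $x,y$ be vertices with $|x-y|>L\ell$. Along a geodesic choose vertices $x=x_0,\dots,x_n=y$ with consecutive distances in $[R\ell,(2R+1)\ell]$, and put $z_i=\phi(x_i)$. By Proposition \ref{m}(2),
$$|z_i-z_{i+1}|\geq3\ell+2\delta,\qquad (z_{i-1}|z_{i+1})_{z_i}\leq\ell .$$
We claim that $(z_0|z_{i+1})_{z_i}\leq\ell+\delta$ for all $i$. This is clear for $i=0$. If it holds for $i-1$, then
$$(z_0|z_{i-1})_{z_i}=|z_{i-1}-z_i|-(z_0|z_i)_{z_{i-1}}\geq2\ell+\delta,$$
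and the claim for $i$ follows from Theorem \ref{hyp}(2), applied to $z_{i-1},z_0,z_{i+1}$ with base point $z_i$. Hence $|z_0-z_{i+1}|\geq|z_0-z_i|+\ell$, and so
$$|\phi(x)-\phi(y)|\geq n\ell\geq\frac{|x-y|}{2R+1}.$$
Together with Proposition \ref{m}, this shows that $\phi$ is an injective quasi-isometric embedding. Thus $\pi_1Z\to G$ is injective with quasiconvex image, which proves Theorem \ref{t1}.

The subdivision is described in Section \ref{sp}, the cover is built in Section \ref{cb}, and Proposition \ref{m} is proved in Section \ref{ce}. Corollary \ref{t2} is deduced in Section \ref{inc}.

\section{Subdivided pieces}\label{sp}

Call the edges of odd type \emph{long}, and those of even type \emph{short}. For $y=(y_1,y_3,\dots,y_{2k-1})\in[q]^k$, let $P_y\subseteq X$ be the union of the $q^k$ faces whose odd coordinates are $y$. All the $P_y$ are copies of one complex $P$, the \emph{piece}, whose faces are indexed by the even coordinates. A long edge of $P$ lies in one face of $P$, and a short edge lies in $q$ faces.

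The connected components of the union of the long edges of $P$ are its \emph{cuffs}. Each cuff is a copy of $K_{q,q}$, and all its edges have the same type, which we call the type of the cuff. Every vertex of $P$ lies on exactly one cuff, and every face has at most one edge on any given cuff. The complex $X$ is recovered from the disjoint union of the $P_y$ as follows: for each cuff $c$, of type $i$ say, the copies of $c$ in $P_y$ and $P_{y'}$ are identified whenever $y,y'$ differ only in coordinate $i$.

Since $k>\frac1d$, we may fix $\lambda>0$ with
$$\epsilon:=d-k\lambda-\frac1k>0 .$$
Subdivide each short edge into $s=\lfloor\lambda\ell\rfloor$ \emph{unit edges}, and each long edge of type $i$ into $\ell_i$ unit edges. Here the $k$ numbers $\ell_i$ have sum $\ell-ks$ and differ by at most 1. Every face now has perimeter $\ell$, and $s\leq\ell_i\leq\ell/k$ for large $\ell$.

For a complex $T$ subdivided in this way, let $e(T)$ be its number of unit edges and $f(T)$ its number of faces. If $c$ is a cuff and $Q$ is a nonempty set of faces of $P$, let $e(Q,c)$ be the number of unit edges which lie on a face of $Q$ and not on $c$, and put $\mu(Q,c)=\frac{e(Q,c)}{\ell|Q|}$.

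\begin{lemma}\label{den}
For every $Q$ and $c$ we have $\mu(Q,c)\geq1-d+\epsilon$. Consequently
$$\theta^{-|Q|}b^{-e(Q,c)}=O(b^{-\epsilon\ell}).$$
\end{lemma}

\begin{proof}
Each face has at least $k-1$ long edges outside $c$, and these belong to no other face of $P$. Their total length is at least $\ell-ks-\ell/k\geq(1-d+\epsilon)\ell$. The second statement follows since $\theta\asymp b^{(d-1)\ell}$.
\end{proof}

\begin{dfn}\
\begin{enumerate}
\item A \emph{tree of size $t$} is a complex $T$ made of copies $P^1,\dots,P^t$ of $P$, where each $P^j$ with $j\geq2$ is glued along one cuff $c_j$, by the identity, to the same cuff of an earlier copy.
\item A \emph{labelling} assigns to each long or short edge a reduced word of the same length, beginning and ending with $a_1$. Words are read in the direction of the face boundaries.
\item A \emph{filling} of $T$ is a labelling together with a map $\iota$ from the faces of $T$ to $[N]$, such that each face $F$, read from side 1, spells $r_{\iota(F)}$.
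\item A \emph{block} is a filling of $P$ with $\iota$ injective.
\item A \emph{port} is a cuff of $P$ together with a labelling of that cuff. A block \emph{uses} the ports obtained by restricting it to the cuffs.
\end{enumerate}
\end{dfn}

For $n\geq4$ there are between $b^{n-3}$ and $b^{n-1}$ reduced words of length $n$ beginning and ending with $a_1$. So a tree $T$ has $\asymp b^{e(T)}$ labellings, and in each of them every face spells a word of $W$. Let $V$ be the number of ports. Then $V\asymp b^{e(c)}$ for every cuff $c$.

Fix an integer $B\geq1$, to be chosen in Section \ref{ce}, and put
$$\eta=\min\Big\{\frac{\lambda}{8B},\ \frac12-d\Big\}.$$
We need a way to say that a filled tree has no unexpected overlaps, with itself or with other relators.

Let $T$ be a filled tree, and let $j_1,\dots,j_h$ be distinct indices outside the image of $\iota$. List the unit edges of $T$, then the positions of $r_{j_1}$, then those of $r_{j_2}$, and so on. A \emph{match} is a pair of intervals which spell equal or mutually inverse words, where the first lies in one of the $r_{j_a}$, and the second lies in one of the $r_{j_a}$ or in the label of an edge of $T$. It pairs the positions of the two intervals in the corresponding order. Given a set of matches, a position in $r_{j_a}$ is \emph{determined} if one of the matches pairs it with an earlier position in the list.

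\begin{dfn}
A filling of a tree $T$ is \emph{generic} if the following hold.
\begin{enumerate}
\item[(G1)] The map $\iota$ is injective.
\item[(G2)] No two distinct intervals of length at least $\eta\ell$ in the edge labels of $T$ spell equal or mutually inverse words.
\item[(G3)] For all $1\leq h\leq B$ and all $j_1,\dots,j_h$ as above, any set of at most $2B$ matches determines at most $(d+\eta)\ell h$ positions.
\end{enumerate}
\end{dfn}

\section{Counting blocks}\label{cb}

In this section we construct the cover $Z$. It will be assembled from the following family.

\begin{prop}\label{fam}
A.a.s.\ there is a nonempty family $\B$ of blocks with the following properties.
\begin{enumerate}
\item Every port is used either by no block of $\B$ or by at least $q$ of them.
\item A filling of a tree of size at most $B$ is generic whenever its restrictions to $P^1,\dots,P^t$ are distinct members of $\B$.
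\end{enumerate}
\end{prop}

\begin{proof}
Put $M=\theta^{f(P)}b^{e(P)}$. Lemma \ref{den}, applied to the set of all faces, gives $V/M\to0$.

We first bound the number of blocks from below. Prescribe labels for the $k$ short sides of a single face. The number of indices $j$ for which $r_j$ is spelled by some labelling of the face with these short sides is binomial, with mean $\asymp Nb^{-ks}$. This mean grows at least like $b^{\epsilon\ell}$, and there are at most $b^{ks}$ prescriptions. By Chernoff's inequality, a.a.s.\ each of these numbers is at least half its mean.

Now label the short edges of $P$ arbitrarily, and then choose distinct indices for the faces one at a time. No conflict arises, since each long edge lies in only one face. If $e'$ is the number of unit edges on the short edges of $P$, then $e(P)=e'+f(P)(\ell-ks)$, and so $b^{e'}(Nb^{-ks})^{f(P)}\asymp M$. Hence a.a.s.\ there are at least $c_0M$ blocks, for a constant $c_0>0$.

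Next, \emph{retain} each block independently with probability
$$\rho=\frac{4qV}{c_0M}.$$
Then a.a.s.\ at least $2qV$ blocks are retained. Call a filling of a tree of size $t\leq B$ a \emph{defect} if it is not generic, its restrictions to $P^1,\dots,P^t$ are distinct retained blocks, and $\iota$ is injective on the faces of $P^1\cup\dots\cup P^{t-1}$. We show that the expected number of defects is $o(V)$, the expectation being over both the relators and the retention.

There are boundedly many trees, so we may fix $T$. Since $e(T)=te(P)-\sum_{j\geq2}e(c_j)$, we have
\begin{equation}\label{base}
\rho^t\theta^{f(T)}b^{e(T)}\asymp\Big(\frac VM\Big)^t\frac{M^t}{V^{t-1}}=V .
\end{equation}

Consider first the defects for which $\iota$ is injective. There are at most $N^{f(T)}$ choices of $\iota$, and $O(b^{e(T)})$ labellings. Each pair is a filling by retained blocks with probability $\rho^t|W|^{-f(T)}$. By (\ref{base}) it suffices to show that (G2) and (G3) rarely fail.

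If (G2) fails, it fails for two intervals of length $n=\lceil\eta\ell\rceil$. Equality of the two words, or of one with the inverse of the other, prescribes at least $(n-1)/2$ letters in terms of earlier ones. There are $O(\ell^2)$ pairs of intervals. So by $(*)$ the fraction of labellings which violate (G2) is $o(1)$.

For fixed $\iota$ and labelling, (G3) depends only on relators outside the image of $\iota$. It is therefore independent of the event that we have a filling by retained blocks. There are at most $N^h$ choices of $j_1,\dots,j_h$, and polynomially many ways to place the intervals of at most $2B$ matches. So by $(*)$, condition (G3) fails with probability at most
$$\sum_{h=1}^B\ell^{O(1)}b^{d\ell h}b^{-(d+\eta)\ell h}=o(1).$$

Now consider the defects for which $\iota$ is not injective. Then $t\geq2$, and a nonempty set $Q$ of faces of $P^t$ carry the same indices as faces of earlier copies. Fix $Q$ and these earlier faces, in one of boundedly many ways. The labels on the edges of $Q$ outside $c_t$ are then determined by the labels of the earlier copies. So there are $O(b^{e(T)-e(Q,c_t)})$ possible labellings, and $\iota$ takes $f(T)-|Q|$ distinct values. The $t$ blocks are distinct, so they are retained independently. The expected number of such defects is therefore
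$$O\big(\rho^t\theta^{f(T)-|Q|}b^{e(T)-e(Q,c_t)}\big)=O(Vb^{-\epsilon\ell}),$$
by (\ref{base}) and Lemma \ref{den}.

By Markov's inequality there are a.a.s.\ at most $V$ defects. Discard the last block of each. At least $qV$ blocks survive, and by induction on $t$ they satisfy (2).

Finally, as long as some port is used by at least one and at most $q-1$ of the surviving blocks, discard those blocks. This happens at most once for each port, so fewer than $qV$ blocks are lost. The remaining family $\B$ is nonempty and satisfies both (1) and (2). Its existence is an event which depends only on the relators, and we have shown that its probability tends to 1.
\end{proof}

We now build the cover. For each $\pi\in\B$ and $y\in[q]^k$, take a copy $P_{\pi,y}$ of $P$, filled by $\pi$. Consider a port, with underlying cuff $c$ of type $i$, which is used by the blocks $\pi_0,\dots,\pi_{n-1}$ of $\B$, where $n\geq q$. For each $a\in\Z/n$ and each choice of the coordinates of $y$ other than $y_i$, identify the copies of $c$ in the $q$ pieces
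$$P_{\pi_{a+y_i},\,y},\qquad y_i\in[q].$$
The subscript $a+y_i$ is taken modulo $n$. Each cuff of each piece takes part in exactly one identification, and the labels agree.

The maps $P_{\pi,y}\to P_y$ combine to a map onto $X$. The cuffs of $P$ are disjoint, and the $q$ pieces around a cuff map bijectively to the $q$ pieces around its image. So this map is a finite covering. Let $Z$ be one of its connected components. Every face of $Z$ reads a relator. Moreover, since $n\geq q$, \emph{the pieces around any one cuff of $Z$ carry distinct blocks.}

\begin{lemma}\label{lift}
Every path in $Z$ which consists of between 1 and $B$ whole edges is the image of a path in a generically filled tree $T$, under a label preserving map $T\to Z$.
\end{lemma}

\begin{proof}
Start with one copy of $P$, mapped onto a piece containing the first edge, and lift the path edge by edge. The current vertex lies on a unique cuff $c$ of the tree. If the next edge is long then it lifts to $c$. If it is short then it belongs to one of the pieces around the image of $c$. We attach a copy of that piece along $c$, unless one is already attached there. This gives a tree of size at most $B$, in which copies sharing a cuff map to different pieces, and so carry different blocks.

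We show by induction on the size $t$ that such a tree carries distinct blocks, so that it is generic by Proposition \ref{fam}(2). Suppose that $P^t$ carries the same block as $P^j$, where $j<t$. Then the cuff $c_t$ of $P^j$ has the same labels as the cuff along which $P^t$ is attached. The tree $P^1\cup\dots\cup P^{t-1}$ satisfies (G2), and its edges have length at least $s\geq\eta\ell$. So these two cuffs coincide. Thus $P^j$ and $P^t$ share a cuff and carry the same block, a contradiction.
\end{proof}

\subsection*{Discussion}
It may be asked why we subdivide so unevenly, and why we throw away nearly all the blocks.

Had all edges been given the same length, we would have $e(P)=(\frac12+\frac1{2q})\ell f(P)$. For small $d$ the expected number of blocks would then tend to 0. Shortening the edges which are shared inside a piece brings the ratio close to 1, for all subcomplexes at once. We do not shrink them to points, since they keep the cuffs disjoint. Because of this, closing up the cover requires only a lower bound on the number of blocks at a port, and no exact equations.

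As for the thinning, a typical port is used by exponentially many blocks, and so a block lies in exponentially many filled trees. It would not help to know that most of these are generic. After thinning, the expected number of filled trees is comparable to the number of blocks, and the rare defects can be removed one by one.

\section{Counting edges}\label{ce}

In this section we show that a generic tree has no substantial short cuts in $G$, and deduce Proposition \ref{m}. Paths in $T$ are now paths of unit edges. A \emph{segment} is a path without backtracking which lies in a single long or short edge. We write $\omega(\gamma)$ for the word read along a path $\gamma$. Every embedded cycle in the 1-skeleton of $T$ has length at least $s$, so closed paths of length less than $s$ are null-homotopic.

\begin{prop}\label{u}
Let $\ell$ be sufficiently large, and let $T$ be a generically filled tree. Let $\gamma$ be a concatenation of $\sigma$ segments, $u$ a reduced word, and $D$ a reduced diagram with boundary word $\omega(\gamma)u^{-1}$. If
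$$\sigma+(2k+2)|D|\leq B,$$
then $\gamma$ is homotopic in $T$, relative to its endpoints, to a path of length less than $|u|+s$.
\end{prop}

\begin{proof}
We use induction on $|D|$, and for fixed $|D|$ on $|\gamma|$. The case $|\gamma|=0$ is trivial.

Call a face of $D$ \emph{old} if its index lies in the image of $\iota$, and \emph{new} otherwise. By (G1) an old face corresponds to a unique face of $T$. Every edge of $D$ has two sides, and each side lies on an old face, on a new face, or on the outside of $D$, along $\gamma$ or along $u$. A side on an old face or along $\gamma$ is a \emph{$T$-side}. It has an \emph{address}, namely the corresponding unit edge of $T$. An edge with two $T$-sides is \emph{consistent} if the two addresses are equal, and \emph{accidental} otherwise. Since no letter equals its own inverse, the two sides of a consistent edge also identify it with its address in the same direction.

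Suppose that a consistent edge has one side along $\gamma$ and the other on an old face. Remove this edge and this face from $D$, and push $\gamma$ across the corresponding face of $T$. This does not change the homotopy class of $\gamma$. It reduces $|D|$ by 1 and increases $\sigma$ by at most $2k+2$, so we are done by induction.

Suppose next that a consistent edge has both sides along $\gamma$. Then $\gamma=\gamma_1\alpha\zeta\alpha^{-1}\gamma_2$, where $\alpha$ is the common address and $\zeta$ is a closed path in $T$. Removing the edge splits $D$ into two diagrams, with boundary words $\omega(\zeta)$ and $\omega(\gamma_1\gamma_2)u^{-1}$. The two occurrences of $\alpha$ lie in different segments, so each of $\zeta$ and $\gamma_1\gamma_2$ consists of at most $\sigma$ segments. By induction $\zeta$ is homotopic to a closed path of length less than $s$, and so it is null-homotopic. We are done by applying the induction hypothesis to $\gamma_1\gamma_2$.

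We may thus assume that no side along $\gamma$ belongs to a consistent edge. We will show that then $|\gamma|<|u|+s$.

Mark the following vertices of $D$: the endpoints of the segments of $\gamma$, the $2k$ corners of each old face, the starting point of the relator on each new face, and all vertices of degree at least 3. A vertex of degree 1 is necessarily the endpoint of a segment, because the relators are cyclically reduced and $u$ and the edge labels are reduced. By Euler's formula, the number of vertices of degree at least 3 is then at most $2|D|+\sigma-1$. So at most $(2k+2)|D|+2\sigma$ vertices are marked. They divide the 1-skeleton of $D$ into arcs, which we call \emph{runs}. By Euler's formula again, the number of runs is at most
$$(2k+3)|D|+2\sigma\leq2B .$$
Each side of a run follows an interval in a single edge label of $T$, in a single new relator, or in $u$.

If one edge of a run is consistent then all its edges are. So a run containing an accidental edge follows two intervals of $T$ which spell equal or inverse words, without the addresses agreeing. These intervals are distinct, since a nonempty reduced word differs from its inverse. By (G2) such a run has length less than $\eta\ell$. Hence the number of accidental edges is at most $2B\eta\ell$.

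Let $n$ be the number of new faces. Let $E_{nn}$, $E_{nT}$, $E_{nu}$ count the edges having one side on a new face and whose other side is, respectively, on a new face, a $T$-side, or along $u$. Then
\begin{equation}\label{per}
\ell n=2E_{nn}+E_{nT}+E_{nu}.
\end{equation}
Let $j_1,\dots,j_h$ be the distinct indices on the new faces, ordered so that their multiplicities satisfy $\nu_1\geq\dots\geq\nu_h$, and put $\nu_{h+1}=0$. Order the positions as in Section \ref{sp}. Charge each edge counted by $E_{nn}+E_{nT}$ to the side which occupies the later position. This is well defined because $D$ is reduced, and the charged side is always on a new face. Let $\kappa_a$ be the number of positions of $r_{j_a}$ which are charged in at least one face.

Fix $g\leq h$. Consider the runs which have one side on a face with index among $j_1,\dots,j_g$, and whose other side is of the same kind or is a $T$-side. They give at most $2B$ matches, which determine every charged position of $r_{j_1},\dots,r_{j_g}$. So by (G3) we have $\kappa_1+\dots+\kappa_g\leq(d+\eta)\ell g\leq\frac12\ell g$. It follows that
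$$E_{nn}+E_{nT}\leq\sum_{a=1}^h\nu_a\kappa_a=\sum_{g=1}^h(\nu_g-\nu_{g+1})(\kappa_1+\dots+\kappa_g)\leq\frac{\ell n}{2}.$$
Comparing with (\ref{per}) we get $E_{nT}\leq E_{nu}$.

Finally, let $E_{Tu}$ count the edges with one $T$-side and one side along $u$, so that $E_{nu}+E_{Tu}\leq|u|$. Each side along $\gamma$ belongs to an edge counted by $E_{nT}$ or $E_{Tu}$, or to an accidental edge. Therefore
$$|\gamma|\leq E_{nT}+E_{Tu}+4B\eta\ell\leq|u|+\frac{\lambda\ell}2<|u|+s .\qedhere$$
\end{proof}

We can now prove Proposition \ref{m}. Given $L$, choose an integer
$$B\geq\frac{2L}{\lambda}+(2k+2)\frac{4L}{1-2d},$$
and let $Z$ be the cover constructed in Section \ref{cb}. Let $x\neq y$ be vertices of $\tilde Z$, before subdivision, with $|x-y|\leq L\ell$. A geodesic between them consists of at most $L\ell/s\leq2L/\lambda$ whole edges. By Lemma \ref{lift} its projection to $Z$ is the image of a path $\gamma$ in a generically filled tree $T$.

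Let $u$ be a shortest word equal to $\omega(\gamma)$ in $G$, so that $|u|=|\phi(x)-\phi(y)|\leq L\ell$. By Theorem \ref{hyp}(1), the word $\omega(\gamma)u^{-1}$ bounds a reduced diagram with at most $\frac{4L}{1-2d}$ faces. So Proposition \ref{u} applies, and $\gamma$ is homotopic in $T$ to a path of length less than $|u|+s$. The image of this path in $Z$ lifts to a path from $x$ to $y$. Hence
$$|\phi(x)-\phi(y)|>|x-y|-s .$$
Since $s\leq\ell$ this gives (2), and since $|x-y|\geq s$ it gives (1). The proofs of Proposition \ref{m} and Theorem \ref{t1} are complete.

\section{Incoherence}\label{inc}

It remains to deduce Corollary \ref{t2}. The following lemma is due in substance to Wise \cite{w1}.

\begin{lemma}\label{l1}
Let $k\geq3$, and let $q$ be sufficiently large in terms of $k$. Then there is a nonzero homomorphism $\psi:\pi_1X_{k,q}\to\Z$ whose kernel is finitely generated but not finitely presented.
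\end{lemma}

\begin{proof}
For each $i\in\{1,\dots,k\}$ and each choice of the coordinates other than $i$ and $i+k$, choose an independent uniform sign. In the face $x$, give side $i$ the sign chosen for $i$ and the corresponding coordinates of $x$, and give side $i+k$ the opposite sign. This is well defined on the edges of $X$, since the sign of side $j$ does not depend on $x_j$. Direct each positive edge along the face boundaries, and each negative edge against them. Every face has $k$ sides of each sign. So counting directed edges along loops defines a homomorphism $\psi:\pi_1X\to\Z$.

Call a face \emph{unimodal} if its positive sides are consecutive. The boundary of such a face consists of two directed paths from a source to a sink. The \emph{ascending link} of a vertex $v$ is the graph whose vertices are the edges directed away from $v$, and whose edges are the unimodal faces with source $v$. The \emph{descending link} is defined likewise, using incoming edges and sinks.

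Let $v$ lie between sides $i$ and $i+1$. The faces at $v$ are indexed by $(x_i,x_{i+1})\in[q]^2$. Such a face is unimodal with source $v$ iff side $i$ is negative and sides $i+1,\dots,i+k-1$ are positive. The signs of the $2q$ edges at $v$, together with the signs of sides $i+2,\dots,i+k-1$ in the $q^2$ faces at $v$, are independent. So the ascending link is obtained from $K_{q,q}$ by keeping each vertex with probability $\frac12$, and then each remaining edge with probability $2^{2-k}$.

Except with probability exponentially small in $q$, each part keeps at least $q/4$ vertices, and any two kept vertices in the same part have a common neighbour. The link is then nonempty and connected. The same holds for the descending link, and $X$ has only $2kq^{2k-2}$ vertices. So for large $q$ we may fix signs for which all these links are nonempty and connected. In particular there is a directed cycle, and so $\psi\neq0$.

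Let $X'$ be the union of the 1-skeleton and the unimodal faces, and let $\hat X'$ be its infinite cyclic cover determined by $\psi$. Realize each unimodal face as a convex polygon with vertices at heights $0,1,\dots,k,\dots,1$. This gives a proper Morse function $h:\hat X'\to\R$, with all vertices at integer heights. By the Morse lemma of Bestvina and Brady \cite[Section 2]{bb}, the space $h^{-1}[-n-1,n+1]$ is obtained from $h^{-1}[-n,n]$, up to homotopy, by coning off ascending and descending links. Since these are nonempty and connected, each inclusion is bijective on components and surjective on fundamental groups.

Thus the compact set $h^{-1}(0)$ is connected, and its fundamental group maps onto $\pi_1\hat X'$. As $\pi_1X'\to\pi_1X$ is onto, $\pi_1\hat X'$ maps onto $K=\ker\psi$. So $K$ is finitely generated.

Let $\hat X$ be the cover of $X$ with fundamental group $K$. It is aspherical and 2-dimensional. If $K$ were finitely presented, then $H_*(\hat X;\Q)$ would be finite dimensional. Writing $\tau$ for a generating deck transformation, the exact sequence
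$$\cdots\to H_i(\hat X;\Q)\xrightarrow{\ \tau-1\ }H_i(\hat X;\Q)\to H_i(X;\Q)\to H_{i-1}(\hat X;\Q)\to\cdots$$
would then give $\chi(X)=0$. But
$$\chi(X)=q^{2k}-2kq^{2k-1}+2kq^{2k-2},$$
which is positive for $q\geq2k$.
\end{proof}

Given $d$, choose $k>\frac1d$, and then $q$ as in Lemma \ref{l1}. By Theorem \ref{t1}, a.a.s.\ $G$ has a quasiconvex subgroup $H$ which may be identified with a finite index subgroup of $\pi_1X_{k,q}$. The restriction of $\psi$ to $H$ has infinite cyclic image, and its kernel has finite index in $\ker\psi$. Finite generation and finite presentability are both invariant under passing between a group and a subgroup of finite index. So this kernel is finitely generated and not finitely presented, which proves Corollary \ref{t2}.

\begin{thebibliography}{99}

\bibitem{a} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

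\bibitem{bb} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

\bibitem{bo} M. Bourdon, \emph{Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow}, Geom. Funct. Anal. 7 (1997).

\bibitem{bh} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{cw} D. Calegari and A. Walker, \emph{Random groups contain surface subgroups}, J. Amer. Math. Soc. 28 (2015).

\bibitem{cwi} D. Calegari and H. Wilton, \emph{3-manifolds everywhere}, preprint, 2014.

\bibitem{fn} M. Farber and T. Nowik, \emph{Topological embeddings into random 2-complexes}, arXiv preprint, 2019.

\bibitem{fls} S. Fisher, M. Linton and P. S\'anchez-Peralta, \emph{Coherent RFRS groups}, preprint, 2026.

\bibitem{gr} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.

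\bibitem{km} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).

\bibitem{kkw} D. Kielak, R. Kropholler and G. Wilkes, \emph{$\ell^2$-Betti numbers and coherence of random groups}, J. London Math. Soc. 106 (2022).

\bibitem{kk} M. Kotowski and M. Kotowski, \emph{Random groups and property (T): \.Zuk's theorem revisited}, J. London Math. Soc. 88 (2013).

\bibitem{ma} J. Mackay, \emph{Conformal dimension via subcomplexes for small cancellation and random groups}, Math. Ann. 364 (2016).

\bibitem{o1} Y. Ollivier, \emph{Sharp phase transition theorems for hyperbolicity of random groups}, Geom. Funct. Anal. 14 (2004).

\bibitem{o2} Y. Ollivier, \emph{Some small cancellation properties of random groups}, Internat. J. Algebra Comput. 17 (2007).

\bibitem{ow} Y. Ollivier and D. Wise, \emph{Cubulating random groups at density less than $1/6$}, Trans. Amer. Math. Soc. 363 (2011).

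\bibitem{w1} D. Wise, \emph{Morse theory, random subgraphs, and incoherent groups}, Bull. London Math. Soc. 43 (2011).

\bibitem{w2} D. Wise, \emph{An invitation to coherent groups}, in: What's next? The mathematical legacy of William P. Thurston, Ann. of Math. Stud. 205, 2020.

\bibitem{z} A. \.Zuk, \emph{Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. 13 (2003).

\end{thebibliography}

\end{document}
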